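# Buy-at-Bulk in Planar Graphs Has a Constant-Factor Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a constant-factor approximation algorithm for uniform multicommodity buy-at-bulk network design in planar graphs. The best previous ratio, even for planar graphs, was logarithmic. Our algorithm never reads the cost function: it outputs one routing that is within a constant factor of optimal for all concave costs at once. For planar graphs, this answers a question of Goel and Post [GP10], who obtained such a guarantee for a single sink. We also show that the problem is APX-hard on planar graphs of treewidth two, so a constant is the right answer.

The main step is to enlarge a bought network so that every demand needs only one of its connected components. Networks designed for different economies of scale can then be joined by light spanners, without any tree embedding.

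For $K_h$-minor-free graphs, we obtain the ratio $O(\log h/\log\log h)$. This dependence on $h$ is optimal for a routing that must serve all concave costs.

## 1 Introduction

The price of capacity in a network usually grows sublinearly, so it pays to route different flows over the same links. The *uniform buy-at-bulk* problem, introduced by Salman, Cheriyan, Ravi, and Subramanian [SCRS97], models this effect. We are given a graph $G=(V,E,\ell)$ with edge lengths, a list of source-sink pairs with demands, and a nondecreasing concave function $f$ with $f(0)=0$. We must choose a path for every pair so as to minimize $\sum_e \ell(e)f(x_e)$, where $x_e$ is the total demand routed over $e$. Shortest paths and Steiner forest are the two extreme cases.

Awerbuch and Azar [AA97] solved the problem by embedding the input metric into a random tree. With the embedding of Fakcharoenphol, Rao, and Talwar [FRT04], their algorithm has ratio $O(\log n)$ on $n$-vertex graphs. Very recently, Gholami and Hajiaghayi [GH26] obtained a ratio logarithmic in the number of pairs, even when every edge has its own cost function. In general graphs one cannot hope for a constant: Andrews [And04] proved $\Omega(\log^{1/4-\epsilon}n)$ hardness for the uniform problem, unless NP has randomized quasi-polynomial-time algorithms.

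Constant ratios are known under two restrictions. One is that all pairs share a *single sink* [GMM01]. The other is that $f(x)=\min\{x,M\}$, which is the *rent-or-buy* problem [KGR02, GKPR07]. Restricting the graph has been less fruitful. Although road and pipeline networks motivate the planar case, to our knowledge no sublogarithmic ratio has been published for it.

**Goal 1.** *Obtain a constant-factor approximation for buy-at-bulk in planar graphs, with arbitrary pairs and an arbitrary concave cost.*

Two lines of work come close to Goal 1. The first chooses the paths without looking at the demands. Tree embeddings belong to this line, as does the deterministic $O(\log n)$-approximation of Srinivasagopalan, Busch, and Iyengar [SBI11] for planar graphs. This approach cannot go further. Series-parallel graphs already require distortion $\Omega(\log n)$ to embed into random trees [GNRS04], and $\Omega(\log n)$ is also a lower bound for demand-oblivious routing in planar graphs (see [SBI11]).

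The second line looks at the demands but not at $f$. Call a routing a *simultaneous $\alpha$-approximation* if it is $\alpha$-approximate for every concave cost. Goel and Estrin [GE03] introduced this objective, and Goel and Post [GP10] achieved a constant for a single sink. Goel and Post ended their paper with the following problem.

**Question 1** ([GP10]). *In which more general settings is a simultaneous $O(1)$-approximation possible?*

They doubted that such a generalization exists, and pointed to the lower bounds for tree embeddings and for multiple sinks.

### 1.1 Our Results

Our main theorem achieves Goal 1 and answers Question 1 for arbitrary pairs in planar graphs.

**Theorem 1.** *There is a randomized polynomial-time algorithm that, given a planar graph with edge lengths and any set of demands, computes with high probability a routing that is a simultaneous $O(1)$-approximation.*

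The result extends to graphs that exclude a minor, and we determine the dependence on the size of the minor.

**Theorem 2.** *Let $h\ge5$. In $K_h$-minor-free graphs, a simultaneous $O(\log h/\log\log h)$-approximation can be computed with high probability in expected polynomial time. There are $K_h$-minor-free instances on which every routing has simultaneous ratio $\Omega(\log h/\log\log h)$.*

Steiner forest has a polynomial-time approximation scheme in planar graphs [BHM11], so one might expect the same of buy-at-bulk. This fails even when $f$ is fixed.

**Theorem 3.** *Buy-at-bulk is APX-hard on planar graphs of treewidth two, with unit lengths, unit demands, and $f(x)=6+x$ for $x>0$.*

Theorems 1 and 3 determine the approximability of the planar problem up to the value of the constant, which we have not optimized.

### 1.2 Key Technical Ideas

Every concave cost is a nonnegative combination of rent-or-buy costs $\min\{x,M\}$. It therefore suffices to find one routing that is good for all $M$. For a fixed $M$, a solution is a set $F$ of *bought* edges. It pays $M\ell(F)$, and each pair pays *rent* proportional to its distance in the contracted graph $G/F$.

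**The previous construction.** Goel and Post [GP10] solve rent-or-buy for many values of $M$. They keep a sequence of solutions $F_0,F_1,\dots$ whose lengths decrease geometrically and whose rents increase geometrically. With a single sink, every $F_i$ is connected and contains the sink. A light approximate shortest-path tree [KRY95] then carries the flow from $F_i$ into $F_{i+1}$. We adopt their reduction to such a sequence.

With many sinks, the last step breaks down. The set $F_i$ can have many components, and one pair can pass through any number of them. The same pair may follow an unrelated route in $G/F_{i+1}$. Moreover, two pairs that share a component of $F_i$ may need different components of $F_{i+1}$, so there is no common target for a shortest-path tree.

**Our construction: an overview of the proof.** We first enlarge each $F_i$ by a factor of three, using the prize-collecting clustering of Bateni, Hajiaghayi, and Marx [BHM11]. We show that a pair $(s,t)$ can then give up all components but one, say $K_i$, while at most doubling its rent. Thus each pair has a sequence of components $K_0,K_1,\dots$, one per level.

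Suppose that at levels $i$ and $i+1$ the pair's rent is small compared with the distance from $s$ to $t$. Then $K_i$ and $K_{i+1}$ both run from near $s$ to near $t$, so each is longer than the gap between them. A second application of the clustering joins *all* such components at the price of another constant factor.

We now build a light subset spanner on each joined component. A pair climbs from $s$ through these spanners, crosses at the last useful level, and descends to $t$. It enters $K_i$ at the vertex nearest to $s$, regardless of its route so far. Hence the stretch does not accumulate over the levels. Light spanners were used earlier, for a single cable type, by Mansour and Peleg [MP94].

**Extension to minor-free graphs.** Subset spanners with stretch $\sigma$ and lightness $\lambda$ give the ratio $O(\sigma+\lambda)$. The spanners of Cohen-Addad, Filtser, Klein, and Le [CFKL20] therefore give a constant for each fixed $h$, but that constant comes from the graph minor structure theorem. Bodwin, Hoppenworth, and Tan [BHT25] give a good trade-off between $\sigma$ and $\lambda$, but measure lightness against a spanning tree of the whole graph. We construct subset spanners with stretch $O(r)$ and lightness $O(h^{4/r})$ from the sparse covers of Conroy and Filtser [CF25].

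## 2 Preliminaries

Throughout, $G=(V,E,\ell)$ is a connected undirected graph with $n$ vertices and positive rational edge lengths. We write $d$ for its shortest-path distance. For $F\subseteq E$, we write $d_F$ for the distance using only edges of $F$, and $d_{G/F}$ for the distance in $G$ when the edges of $F$ have length zero. A *component of $F$* is a connected component of $(V,F)$, and may be a single vertex. Logarithms are to base two.

A *demand* is a triple $(s_j,t_j,w_j)$, where $s_j\ne t_j$ and $w_j$ is a positive integer given in binary. Let $W=\sum_jw_j$. A *routing* $\mathcal P$ consists of an $s_j$–$t_j$ path $P_j$ for each $j$. The *load* of an edge $e$ is $x_e=\sum_{j:e\in P_j}w_j$.

A *concave cost* is a function $f$ on $\{0,\dots,W\}$ with $f(0)=0$ whose increments are nonnegative and nonincreasing. We set
$$\mathrm{cost}_f(\mathcal P)=\sum_e\ell(e)f(x_e),\qquad \mathsf{Opt}_f=\min_{\mathcal P}\mathrm{cost}_f(\mathcal P).$$
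When $f(x)=\min\{x,M\}$, we write $\mathrm{cost}_M$ and $\mathsf{Opt}_M$. The following observation is standard [GE03, GP10].

**Observation 1.** *If $\mathrm{cost}_M(\mathcal P)\le\alpha\,\mathsf{Opt}_M$ for all $M\in\{1,\dots,W\}$, then $\mathcal P$ is a simultaneous $\alpha$-approximation.*

*Proof.* Let $g_M=f(M)-f(M-1)$ for $1\le M\le W$, let $g_{W+1}=0$, and put $c_M=g_M-g_{M+1}\ge0$. Then $f(x)=\sum_{M=1}^Wc_M\min\{x,M\}$. If $\mathcal P^*$ is optimal for $f$, then
$$\mathrm{cost}_f(\mathcal P)=\sum_Mc_M\,\mathrm{cost}_M(\mathcal P)\le\alpha\sum_Mc_M\,\mathrm{cost}_M(\mathcal P^*)=\alpha\,\mathsf{Opt}_f.\qquad\square$$

**Rent-or-buy.** For $F\subseteq E$, define
$$\mathrm{rent}(F)=\sum_jw_j\,d_{G/F}(s_j,t_j).$$
Then $\mathsf{Opt}_M=\min_F\big(M\ell(F)+\mathrm{rent}(F)\big)$. In one direction, buy the edges of load at least $M$. In the other, route along shortest paths of $G/F$.

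**Theorem 4** ([KGR02, GKPR07]). *There are an absolute constant $\rho$ and a randomized polynomial-time algorithm that, given any graph, demands, and $M\ge1$, finds with probability at least $1/2$ a set $F$ with $M\ell(F)+\mathrm{rent}(F)\le\rho\,\mathsf{Opt}_M$.*

We repeat each call and keep the cheapest output, so that with high probability all calls succeed. We assume from now on that they do.

**Subset spanners.** We say that $G$ *has $(\sigma,\lambda)$-subset spanners* if, for every connected subgraph $K$ of $G$, one can compute a set $H\subseteq E$ such that
$$\ell(H)\le\lambda\,\ell(K)\qquad\text{and}\qquad d_H(u,v)\le\sigma\,d(u,v)\quad\text{for all }u,v\in V(K).$$
The distance on the right is measured in $G$, not in $K$.

**Theorem 5** (Klein [Kle06]). *Planar graphs have $(2,O(1))$-subset spanners, computable in polynomial time.*

**Sparse covers.** The next theorem is needed only in Section 5. It is the sparse cover theorem of [CF25] with $\epsilon=1$.

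**Theorem 6** (Conroy and Filtser [CF25]). *There is $p=O(h^4)$ with the following property. For every $K_h$-minor-free graph with edge lengths and every $R>0$, one can compute in expected polynomial time a family of vertex sets such that:*

1. *any two vertices of one set are at distance at most $9R$ in the graph;*
2. *every ball of radius $R$ is contained in some set;*
3. *every vertex belongs to at most $p$ sets.*

## 3 The Routing Algorithm

The algorithm relies on the following lemma, which holds in every graph. We prove it in Section 4.

**Lemma 1** (Closure). *Given $F\subseteq E$, one can compute in polynomial time a set $F^+\supseteq F$ with $\ell(F^+)\le3\ell(F)$ such that:*

1. ***(One component suffices.)** For all $s,t\in V$, some component $K$ of $F^+$ satisfies*
$$d(s,K)+d(t,K)\le2\,d_{G/F}(s,t).$$
2. ***(Long neighbors merge.)** If components $K,K'$ of $F$ satisfy $d(K,K')<\min\{\ell(K),\ell(K')\}$, then they lie in one component of $F^+$.*

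We first choose the levels, by a variant of the pruning step in [GP10].

**Lemma 2.** *One can compute in polynomial time edge sets $F_0,\dots,F_m$ and numbers $B_i\ge\ell(F_i)$ and $R_i\ge\mathrm{rent}(F_i)$ such that:*

1. *$R_0=0$ and $B_m=0$;*
2. *$B_{i+1}\le B_i/2$ and $R_i\le R_{i+1}/2$ for every $i<m$;*
3. *for every $M\in\{1,\dots,W\}$, some $i$ satisfies $MB_i+R_i\le4\rho\,\mathsf{Opt}_M$.*

*Proof.* Form a pool consisting of $\varnothing$, $E$, and the outputs of Theorem 4 for $M=1,2,4,\dots,2^{\lceil\log W\rceil}$. Associate with each set $F$ the pair $(\ell(F),\mathrm{rent}(F))$, with each nonzero coordinate rounded up to an integer power of two. Keep one set for each coordinatewise minimal pair. List these pairs as $(B_i,R_i)$, in decreasing order of $B_i$.

The $R_i$ then increase strictly, and item 2 follows from the rounding. Item 1 holds because $\mathrm{rent}(E)=0$ and $\ell(\varnothing)=0$.

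For item 3, let $M'$ be the power of two with $M\le M'<2M$. The set $F$ computed for $M'$ satisfies
$$M\ell(F)+\mathrm{rent}(F)\le\rho\,\mathsf{Opt}_{M'}\le2\rho\,\mathsf{Opt}_M.$$
Rounding loses at most another factor of two, and some retained pair is coordinatewise no larger than the rounded pair of $F$. $\square$

Since lengths are positive, $F_m=\varnothing$. Hence $R_m>0$ and $m\ge1$.

**The routing algorithm.** Suppose that $G$ has $(\sigma,\lambda)$-subset spanners.

> **Algorithm 1:** $\mathrm{Route}(G,\{(s_j,t_j,w_j)\}_j)$
>
> 1. Compute $F_0,\dots,F_m$ by Lemma 2.
> 2. For $0\le i\le m$, let $A_i=F_i^+$.
> 3. For $0\le i<m$, let $Y_i=(A_i\cup A_{i+1})^+$. Compute a subset spanner for each component of $Y_i$, and let $H_i$ be their union.
> 4. For each demand, with endpoints $s$ and $t$:
>    - (a) For every $i$, choose a component $K_i$ of $A_i$ minimizing $a_i=d(s,K_i)+d(t,K_i)$. Let $p_i$ and $q_i$ be vertices of $K_i$ nearest to $s$ and to $t$, respectively.
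>    - (b) Let $z\ge0$ be the least index with $a_{z+1}\ge d(s,t)/3$.
>    - (c) Form a walk through $p_0,p_1,\dots,p_z,q_z,\dots,q_1,q_0$. For $i<z$, join $p_i$ to $p_{i+1}$ and $q_{i+1}$ to $q_i$ by shortest paths in $H_i$. Join $p_z$ to $q_z$ by a shortest path in $H_z$.
>    - (d) Route the demand on a simple $s$–$t$ path contained in this walk.

We call the paths taken in $H_i$ in step 4(c) the *level-$i$ part* of the walk. This part is empty for $i>z$.

**Lemma 3.** *For every demand, step 4(c) defines an $s$–$t$ walk. For $0\le i<m$, its level-$i$ part has length at most*
$$2\sigma\big(d_{G/F_i}(s,t)+3\,d_{G/F_{i+1}}(s,t)\big).$$

*Proof.* Let $L=d(s,t)$. By item 1 of Lemma 1,
$$a_i\le2\,d_{G/F_i}(s,t)\qquad\text{for all }i.\tag{1}$$
Since $R_0=0$, we have $a_0=0$, so $p_0=s$ and $q_0=t$. Since $A_m=\varnothing$, the component $K_m$ is a single vertex, so $a_m\ge L$. Thus $z$ exists, $z<m$, and $a_i<L/3$ for every $i\le z$.

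For $i\le z$, the component $K_i$ contains a path from $p_i$ to $q_i$. Therefore
$$\ell(K_i)\ge d(p_i,q_i)\ge L-a_i>2L/3.\tag{2}$$
For $i<z$, the triangle inequality through $s$ and through $t$ gives
$$d(p_i,p_{i+1})+d(q_i,q_{i+1})\le a_i+a_{i+1}<2L/3.\tag{3}$$

Fix $i<z$, and consider the components of $A_i\cup A_{i+1}$ that contain $K_i$ and $K_{i+1}$. By (2), each has length more than $2L/3$. By (3), their distance is less than $2L/3$. Item 2 of Lemma 1 places $p_i,q_i,p_{i+1},q_{i+1}$ in one component of $Y_i$. Both level-$i$ paths therefore exist, and by (3) their total length is at most $\sigma(a_i+a_{i+1})$.

At level $z$, both $p_z$ and $q_z$ belong to $K_z$, and hence to one component of $Y_z$. The path between them exists and has length at most
$$\sigma(a_z+L)\le\sigma(a_z+3a_{z+1}).$$
In both cases, the stated bound follows from (1). $\square$

**Lemma 4.** *If $G$ has $(\sigma,\lambda)$-subset spanners, then Algorithm 1 returns a simultaneous $112\rho\max\{\sigma,\lambda\}$-approximation.*

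*Proof.* By Lemmas 1 and 2,
$$\ell(H_i)\le\lambda\,\ell(Y_i)\le9\lambda(B_i+B_{i+1})\le14\lambda B_i.\tag{4}$$
Let $\Lambda_i$ be the total length of the level-$i$ parts of all walks, where the walk of demand $j$ is weighted by $w_j$. By Lemma 3,
$$\Lambda_i\le2\sigma(R_i+3R_{i+1})\le7\sigma R_{i+1}.\tag{5}$$

Fix $M\in\{1,\dots,W\}$, and let $k$ be the index given by item 3 of Lemma 2. Put $H^*=\bigcup_{k\le i<m}H_i$. We bound $\min\{x_e,M\}$ by $M$ on $H^*$ and by $x_e$ elsewhere. A walk can use an edge outside $H^*$ only at a level below $k$, and step 4(d) only removes edges. Summing the geometric series in (4) and (5), we get
$$\begin{aligned}
\mathrm{cost}_M(\mathcal P)&\le M\sum_{k\le i<m}\ell(H_i)+\sum_{i<k}\Lambda_i\\
&\le28\lambda MB_k+14\sigma R_k\\
&\le112\rho\max\{\sigma,\lambda\}\,\mathsf{Opt}_M.
\end{aligned}$$
The routing does not depend on $M$, so Observation 1 applies. $\square$

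*Proof of Theorem 1.* Apply Lemma 4 with the spanners of Theorem 5. There are $O(\log(2W))$ levels, and every step takes polynomial time. $\square$

**Remark 1.** The guarantee extends, with an extra factor of two, to nondecreasing subadditive costs, such as those obtained by buying whole cables from a catalogue. Such a cost satisfies $f(x)\le(1+x/y)f(y)$ for all $x,y\ge1$. Define $g(0)=0$ and $g(x)=\min_{1\le y\le W}(1+x/y)f(y)$ for $x\ge1$. Then $g$ is a concave cost, and $f\le g\le2f$ on $\{0,\dots,W\}$.

## 4 The Closure of an Edge Set

This section proves Lemma 1. The procedure and its length bound are those of prize-collecting clustering [BHM11], which builds on the moat-growing method of Goemans and Williamson [GW95]. We give the details because we need a property of individual paths, stated as Lemma 6.

### 4.1 Growing and Pruning Clusters

Contract every component of $F$ to a *node*, and delete loops. In this section, $G/F$ denotes the resulting multigraph. Give node $K$ the potential $\phi(K)=\ell(K)$. For a set $S$ of nodes, let $\phi(S)$ be its total potential, and let $\partial S$ be the set of edges leaving it.

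We maintain a partition of the nodes into *clusters*, starting with singletons. Every set $S$ that is ever a cluster has a variable $y_S$, initially zero. These sets form a laminar family $\mathcal S$. The *budget* of $S\in\mathcal S$ is
$$\phi(S)-\sum_{S'\in\mathcal S,\ S'\subseteq S}y_{S'}.$$
A current cluster is *active* if its budget is positive. An edge $e$ is *tight* if $\sum_{S:e\in\partial S}y_S=\ell(e)$.

While there is an active cluster, we do the following.

- If a tight edge leaves an active cluster, select that edge and merge the two clusters that it joins.
- Otherwise, raise $y_S$ at unit rate for all active clusters $S$. Stop when a budget reaches zero or an edge leaving an active cluster becomes tight.

The process ends after $O(n)$ events, and the selected edges form a forest. Budgets stay nonnegative, and every edge satisfies
$$\sum_{S:e\in\partial S}y_S\le\ell(e).\tag{6}$$
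Call $S\in\mathcal S$ *dead* if at some time it is a cluster with budget zero. Its budget then remains zero. All final clusters are dead, so $\sum_Sy_S=\ell(F)$.

Next we prune. While some dead set has exactly one remaining selected edge leaving it, delete that edge. Let $J$ be the set of surviving edges, and define $F^+=F\cup J$.

**Lemma 5.** $\ell(J)\le2\ell(F)$.

*Proof.* Every edge of $J$ is tight, so $\ell(J)=\sum_Sy_S|J\cap\partial S|$. Consider a moment at which the variables are growing. The edges of $J$ between current clusters form a forest on those clusters. By the pruning rule, no inactive cluster has degree one in this forest. The active clusters therefore have average degree at most two. Hence $\sum_Sy_S|J\cap\partial S|$ grows at most twice as fast as $\sum_Sy_S$, whose final value is $\ell(F)$. $\square$

### 4.2 The Components Met by a Path

**Lemma 6.** *Let $Q$ be a simple path in $G/F$. Its nodes can be divided into* minor *and* major *nodes so that the minor nodes have total potential at most $\ell(Q)$, and all major nodes lie in one component of $F^+$.*

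*Proof.* Call a node of $Q$ minor if it belongs to a dead set that does not contain all of $V(Q)$. Call it major otherwise.

Consider the maximal sets among the dead sets that meet $V(Q)$ without containing it. They are pairwise disjoint and cover the minor nodes. Let $Z$ be one of them. Since $Z$ is dead, $\sum_{S\subseteq Z}y_S=\phi(Z)$. The sets $S\subseteq Z$ that avoid $Q$ contribute at most $\phi(Z\setminus V(Q))$, because the maximal ones among them are disjoint and have nonnegative budgets. Thus
$$\phi(Z\cap V(Q))\le\sum_{S\subseteq Z,\ S\cap V(Q)\ne\varnothing}y_S.$$
Every set $S$ in this sum meets $Q$ without containing it, so $\partial S$ contains an edge of $Q$. Summing over $Z$ and applying (6) bounds the potential of the minor nodes by $\ell(Q)$.

Now let $K$ and $K'$ be major nodes. Every dead set containing one of them contains both. In particular, they lie in the same final cluster, so before pruning they are joined by a path of selected edges. This path crosses the boundary of each dead set an even number of times. As long as it is intact, none of its edges can be the only selected edge leaving a dead set. Hence the whole path survives. $\square$

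*Proof of Lemma 1.* Lemma 5 gives $\ell(F^+)\le3\ell(F)$.

For item 1, let $Q$ be a shortest path in $G/F$ from the node containing $s$ to the node containing $t$. When we lift $Q$ to $G$, traversing a node costs at most its potential. If $Q$ has no major node, Lemma 6 gives $d(s,t)\le2\ell(Q)$, and we take $K$ to be the component of $F^+$ containing $s$.

Otherwise, let $K$ be the component of $F^+$ containing the major nodes. Lift the part of $Q$ up to its first major node and the part from its last major node onward. These parts connect $s$ and $t$ to $K$, and they traverse only minor nodes, each at most once. Their total length is at most $2\ell(Q)$.

For item 2, let $Q$ be a shortest path between the nodes $K$ and $K'$ in $G/F$. Then
$$\ell(Q)\le d(K,K')<\min\{\phi(K),\phi(K')\}.$$
By Lemma 6, neither node can be minor, so they lie in one component of $F^+$. $\square$

## 5 Extension to Minor-Free Graphs

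Planarity entered the proof only through Theorem 5. We replace it with the following trade-off.

**Lemma 7.** *For all integers $h\ge5$ and $r\ge1$, every $K_h$-minor-free graph has $(O(r),O(h^{4/r}))$-subset spanners, computable in expected polynomial time. The hidden constants are absolute.*

*Proof of the upper bound in Theorem 2.* Take $r=\lceil8\log h/\log\log h\rceil$, so that $h^{4/r}\le\sqrt{\log h}$. Both parameters in Lemma 7 are then $O(\log h/\log\log h)$. Apply Lemma 4. $\square$

In the rest of this section, we regard each edge as a segment, and allow paths to end at interior *points* of edges. Any finite set of points can be turned into vertices by subdivision, which preserves $K_h$-minor-freeness. A simple path between original vertices uses only whole edges. We may therefore discard all partial edges from the final spanner.

### 5.1 A Spanner for One Scale

Let $p=O(h^4)$ be as in Theorem 6, and put $\gamma=2p^{1/r}=O(h^{4/r})$. We use the ball growing of Awerbuch [Awe85] until so few centers remain that we can afford a sparse cover.

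**Lemma 8.** *Given a finite set $X$ of points and $\Delta>0$, one can compute a union $H$ of paths with $\ell(H)\le(\gamma+23)|X|\Delta$ such that $d_H(x,y)\le94r\Delta$ whenever $x,y\in X$ and $d(x,y)\le\Delta$.*

*Proof.* Let $\Gamma$ be the unweighted graph on $X$ that joins points at distance at most $\Delta$. Adding an edge of $\Gamma$ to $H$ means adding a shortest path between its ends. Start with $U=X$, and let $N_i(x)$ be the ball of radius $i$ around $x$ in the current graph $\Gamma[U]$.

While some $x\in U$ and $0\le i<r$ satisfy $|N_{i+1}(x)|\le\gamma|N_i(x)|$, add a breadth-first tree of $N_{i+1}(x)$ to $H$ and remove $N_i(x)$ from $U$. This costs at most $\gamma\Delta$ per removed point. When an edge of $\Gamma$ first loses an endpoint, both of its endpoints lie in the added tree. Their distance in $H$ is then at most $2r\Delta$.

When the loop ends, every $x\in U$ has $|N_r(x)|>\gamma^r=2^rp$. Choose a maximal set of *leaders* with pairwise distances more than $2r$ in $\Gamma[U]$. Their balls of radius $r$ are disjoint, so there are at most $|X|/(2^rp)$ leaders. Add a breadth-first forest of $\Gamma[U]$ rooted at the leaders. It has depth at most $2r$ and costs at most $\Delta$ per point of $U$. The total cost so far is at most $\gamma|X|\Delta$.

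Finally, apply Theorem 6 with $R=(4r+1)\Delta$. In each set of the cover, join one leader to all other leaders of that set by shortest paths. These stars cost at most
$$p\cdot\frac{|X|}{2^rp}\cdot9(4r+1)\Delta\le23|X|\Delta.$$
If $xy$ is an edge of $\Gamma[U]$, then the roots of $x$ and $y$ in the forest are at distance at most $R$. They therefore lie in a common star, and
$$d_H(x,y)\le4r\Delta+18R\le94r\Delta.\qquad\square$$

### 5.2 Proof of Lemma 7

It remains to combine the scales without paying for their number. Reductions of this kind were developed in [CW18, BLW17, Le20, LS23]. Since we can lose a constant factor in the stretch, we give a short direct argument. We maintain a shrinking tree, and the length that it loses at each scale pays for that scale.

Let $K$ be the given connected subgraph. We maintain a union $H$ of paths and an abstract tree $T$ with at most $n$ nodes. Each node of $T$ is located at a point of $G$. Each edge of $T$ represents a path in $H$ between its ends and has the length of that path. Initially, $T$ and $H$ are both a spanning tree of $K$.

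Let $\delta_0$ be the minimum edge length of $G$. We run one round for each of $\delta=\delta_0,14\delta_0,14^2\delta_0,\dots$, ending with the first value that is at least $\ell(K)$. We maintain the following invariant.

> **(I)** At the start of round $\delta$, every vertex of $K$ is within $H$-distance $\delta$ of a node of $T$.

A round has three steps.

**Step 1: erode.** Root $T$ at any node. Keep the root and every point of $T$ that has a descendant at tree distance at least $\delta$, and delete the rest. A point at which an edge is cut becomes a leaf. The number of nodes does not increase, and each deleted node is within tree distance $\delta$ of a surviving node.

Clear all marks from earlier rounds, and *mark* every node of degree at least three. Below each non-root leaf of the new tree, a path of length $\delta$ was deleted, and these paths are disjoint. There are no more marked nodes than non-root leaves. Hence $T$ has lost length at least $\delta$ per marked node.

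**Step 2: exchange.** Call a path between two nodes of $T$ *free* if none of its interior nodes is marked. Suppose that nodes $x,y$ satisfy $d(x,y)\le11\delta$, and that the tree path $T[x,y]$ contains a free subpath of length at least $12\delta$. Choose an inclusion-minimal such subpath, with ends $a$ and $b$, and do the following.

- Delete its edges and interior nodes from $T$.
- Add a shortest $x$–$y$ path to $H$, and add the corresponding edge to $T$. If this path has length zero, identify $x$ and $y$ instead.
- Mark $x$, $y$, $a$, and $b$.

Repeat for as long as such a pair exists.

Unmarked nodes always have degree at most two, so $T$ remains a tree. No marked node is deleted, and each exchange shortens $T$ by at least $\delta$. Each exchange deletes a node or an edge of length at least $12\delta$, and creates neither. Hence there are at most $2n$ exchanges.

By minimality, every node deleted in an exchange is at distance less than $12\delta$ from $a$ along the deleted path. This path remains in $H$. Divide the deleted nodes, according to their distance from $a$ along it, into at most $12$ *groups* of diameter at most $\delta$.

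**Step 3: connect.** For each group, choose as its *witness* one surviving node within distance $5\delta$ of the group in $G$, if there is such a node. Let $X$ consist of the marked nodes and the witnesses. Add to $H$ the output of Lemma 8 for $X$ and $\Delta=29\delta$.

**The invariant.** Invariant (I) holds initially. After Step 1, every vertex of $K$ is within $H$-distance $2\delta$ of a node. If Step 2 deletes that node, then a marked node lies within a further $12\delta$. Thus (I) holds for the next round, whose parameter is $14\delta$.

**The length.** Suppose that $T$ loses length $\mu$ in a round. Step 1 marks at most one node per $\delta$ of lost length. Each exchange loses at least $\delta$, and contributes at most four marked nodes and twelve witnesses. Therefore $\delta|X|\le16\mu$. The length added to $H$ in this round is at most
$$11\mu+29(\gamma+23)\,\delta|X|=O(\gamma)\,\mu.$$
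The losses over all rounds sum to at most $\ell(K)$. It follows that $\ell(H)=O(\gamma)\,\ell(K)$.

**The stretch.** We use the following consequence of the stopping rule in Step 2.

**Claim 1.** *Let $x,y$ be nodes that survive Step 2, with $d(x,y)\le11\delta$. Then either $d_H(x,y)<12\delta$, or each of $x$ and $y$ is within $H$-distance $12\delta$ of a marked node.*

*Proof.* Every free subpath of $T[x,y]$ has length less than $12\delta$. If $T[x,y]$ is itself free, the first alternative holds. Otherwise, the subpaths from $x$ and from $y$ to their nearest marked interior nodes are free, and the second holds. $\square$

Let $u,v$ be distinct vertices of $K$. Consider the first round with $\delta\ge d(u,v)$, so that $\delta\le14\,d(u,v)$. After Step 1, there are nodes $x,y$ with $d_H(u,x)\le2\delta$ and $d_H(v,y)\le2\delta$. They satisfy $d(x,y)\le5\delta$.

We show that either $d_H(x,y)<12\delta$, or both $x$ and $y$ are within $H$-distance $12\delta$ of $X$.

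- If both survive Step 2, this follows from Claim 1.
- If both are deleted, each is within $H$-distance $12\delta$ of a marked node.
- Suppose that exactly one is deleted, say $x$. Then $x$ is within $H$-distance $12\delta$ of a marked node. The group of $x$ has a witness $y'$, because $y$ was eligible. Moreover, $d(y,y')\le5\delta+\delta+5\delta=11\delta$. By Claim 1, the node $y$ is within $H$-distance $12\delta$ of $y'$ or of a marked node.

In the second alternative, the two points of $X$ are at distance at most $12\delta+5\delta+12\delta=29\delta$, so Step 3 connects them. In either alternative,
$$d_H(u,v)\le4\delta+24\delta+94r\cdot29\delta=O(r)\,d(u,v).$$

The number of rounds is polynomial in the input size, and each round handles polynomially many points. This completes the proof of Lemma 7. $\square$

## 6 Lower Bounds

### 6.1 The Dependence on the Excluded Minor

We use the usual girth obstruction to sparse spanners.

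*Proof of the lower bound in Theorem 2.* We may assume that $h$ is large. Let $g$ be the largest integer with $(2g)^{g+1}<h$, so that $g=\Theta(\log h/\log\log h)$. By a theorem of Erdős and Sachs [ES63], there is a connected $2g$-regular graph of girth greater than $g$ on $n\le(2g)^{g+1}$ vertices. It has $gn$ edges, and it is $K_h$-minor-free because $n<h$.

Give each edge length one, and place a unit demand between its endpoints. The optimum is $gn$ for $f(x)=x$, and $n-1$ for $f(x)=\min\{x,1\}$.

A routing that uses at least half of the edges has ratio at least $g/2$ for the second cost. Any other routing sends at least half of the demands along paths that avoid their own edges. These paths have length at least $g$, so the routing has ratio at least $g/2$ for the first cost. $\square$

### 6.2 APX-Hardness in Planar Graphs

*Proof of Theorem 3.* We reduce from Max-Cut in cubic graphs, which is APX-hard [AK00]. Let $\Gamma$ be a cubic graph with $m$ edges and maximum cut size $c^*\ge m/2$.

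Start with a triangle on three *hubs* $A,B,C$, and add the following *terminals*.

- For each vertex $v$ of $\Gamma$, add $x_v$, adjacent to $A$ and $B$.
- For each ordered pair $(u,v)$ with $uv\in E(\Gamma)$, add $y_{uv}$, adjacent to $B$ and $C$, and $z_{uv}$, adjacent to $C$ and $A$.

For each such ordered pair, create the three unit demands
$$(x_u,y_{uv}),\qquad(y_{uv},z_{uv}),\qquad(z_{uv},x_v).$$
All edges have length one. The graph is a 2-tree, so it is planar and has treewidth two. There are $N=2m/3+4m$ terminals and $6m$ demands, and every terminal belongs to at most six demands. The cost of a routing is six times the number of edges used, plus the total length of its paths.

**From routings to assignments.** An *assignment* $\pi$ maps each terminal to an adjacent hub. Let $b(\pi)$ be the number of demands whose endpoints receive different hubs. Routing through the assigned hubs costs at most
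$$6N+12m+b(\pi)+18,\tag{7}$$
where the last term pays for the three edges of the triangle.

Conversely, take any routing. Assign to each terminal a hub to which it is joined by a used edge, and call this assignment $\pi$. Suppose that $q$ terminals have both of their edges used. Every path has length at least two. A demand counted by $b(\pi)$ has a path of length at least three, unless it involves one of those $q$ terminals. At most $6q$ demands do so. Hence the routing costs at least
$$6(N+q)+12m+b(\pi)-6q=6N+12m+b(\pi).\tag{8}$$

**From assignments to cuts.** The hubs of the terminals $x_v$ define a cut of $\Gamma$, say of size $c$. Consider the three demands of an ordered pair $(u,v)$. Their endpoints can agree only at $B$, at $C$, and at $A$, respectively. Agreement on the middle demand is always attainable, and it excludes the other two. The two outer demands can both agree exactly when $\pi(x_u)=B$ and $\pi(x_v)=A$, which holds for exactly $c$ ordered pairs. Thus $b(\pi)\ge4m-c$, with equality for a suitable choice of the remaining hubs.

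Since $6N=28m$, equation (7) gives $\mathsf{Opt}_f\le44m-c^*+18$. By (8), a routing of cost $\kappa$ yields in polynomial time a cut of size at least $44m-\kappa$. For $\epsilon\le1$, a $(1+\epsilon)$-approximate routing therefore yields a cut of size at least
$$c^*-18-\epsilon(44m+18)\ge(1-88\epsilon)c^*-36.$$
The additive term is at most $\epsilon c^*$ when $m\ge72/\epsilon$, and smaller instances can be solved by exhaustive search. The theorem follows. $\square$
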